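# Uniform rationality of twist representation zeta functions in zero and positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stasinski and Zordan proved that the twist zeta function of a twist rigid compact $p$-adic analytic group is virtually rational. For an affine group scheme $\mathbf G$ of finite type over $\mathbb Z$, we prove virtual rationality for the groups $\mathbf G(\mathcal O)$, uniformly over all compact discrete valuation rings $\mathcal O$ of large residue characteristic. This includes rings of positive characteristic. The denominator has a fixed shape, and the zeta function depends only on the residue field. The same holds for the ordinary representation zeta function. We deduce Onn's conjecture in large residue characteristic, with a bound independent of the level. For every prime, we also extend the Stasinski–Zordan theorem to a two-variable theorem with no rigidity hypothesis.

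## 1. Introduction

Characters are complex and continuous, and $0\in\mathbb N$. For a profinite group $G$, the group $\operatorname{Lin}(G)$ of linear characters acts on $\operatorname{Irr}(G)$ by multiplication. Its orbits are the *twist classes*. Put
$$\zeta_G(s)=\sum_{\chi\in \operatorname{Irr}(G)}\chi(1)^{-s},\qquad \widetilde\zeta_G(s)=\sum_{\chi\in \operatorname{Irr}(G)/\operatorname{Lin}(G)}\chi(1)^{-s}.$$
We write $\zeta^*_G$ for either series, and call $G$ *$\ast$-rigid* if its coefficients are finite. A Dirichlet series is *virtually rational in $q^{-s}$* if it is a finite sum $\sum m_i^{-s}f_i(q^{-s})$, with positive integers $m_i$ and rational functions $f_i$ over $\mathbb Q$.

### Previous results

Jaikin-Zapirain [JZ] proved that $\zeta_G$ is virtually rational for rigid compact $p$-adic analytic groups with $p$ odd. Stasinski and Zordan proved this for all $p$ [SZ1], and then proved it for $\widetilde\zeta_G$ when $G$ is twist rigid [SZ2]. These theorems treat one group and one prime at a time, in characteristic zero. Uniformity in $p$ is known for nilpotent groups [SV, HMR] and for suitable principal congruence subgroups in characteristic zero [AKOV].

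Virtual rationality in positive characteristic is posed as a problem in [LL, Problem 6.2] and [SZ1, §1.3]. It is known by explicit computation in small rank: for $\mathrm{SL}_2$ with $p$ odd [JZ], for the twist zeta function of $\mathrm{GL}_2$ with $p$ odd [HäS], and in type $A_2$ with $p>3$ [OPS].

Onn [On] conjectured that the complex group algebra of the automorphism group of a finite $\mathcal O$-module of given type depends only on the residue field. The basic case is $\mathrm{GL}_n(\mathcal O/\pi^\ell)$. Apart from small rank, this case is known for $\ell=2$ [Si]. Hadas [Ha] proved
$$\mathbb C[\mathbf G(\mathbb F_q[\pi]/\pi^\ell)]\cong\mathbb C[\mathbf G(W_\ell(\mathbb F_q))]$$
for smooth linear $\mathbf G$, when $p$ exceeds a bound depending on both $\mathbf G$ and $\ell$. Because of the dependence on $\ell$, this does not compare the compact groups for any fixed $p$.

### New results

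Below, $\mathcal O$ is a compact discrete valuation ring of either characteristic and any ramification. It has uniformiser $\pi$ and residue field $\mathbb F_q$ of characteristic $p$.

**Theorem A.** *Let $\mathbf G$ be an affine group scheme of finite type over $\mathbb Z$. There are constants $p_0,C$ and finitely many triples $(a_i,b_i,c_i)\in\mathbb Z\times\mathbb N^2$, with $(b_i,c_i)\ne(0,0)$, such that the following hold for every $\mathcal O$ with $p\ge p_0$.*

1. *We have*
$$\sum_{\ell\ge1}\zeta^*_{\mathbf G(\mathcal O/\pi^\ell)}(s)\,t^\ell=\frac{A_q(s,t)}{\prod_i(1-q^{a_i-b_is}t^{c_i})}.$$
*Here $A_q$ is a $\mathbb Q$-linear combination of terms $m^{-s}t^j$ with $m\le q^C$ and $j\le C$. It depends on $\mathcal O$ only through $q$.*

2. *Whether $\mathbf G(\mathcal O)$ is $\ast$-rigid depends only on $q$. If it is, then*
$$\zeta^*_{\mathbf G(\mathcal O)}(s)=\frac{B_q(s)}{\prod_{b_i>0}(1-q^{a_i-b_is})}$$
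*for a Dirichlet polynomial $B_q$ depending only on $q$.*

In particular, in case 2 the series continues meromorphically to $\mathbb C$. Unless it is a finite sum, Landau's theorem shows that its abscissa of convergence lies in the fixed finite set $\{a_i/b_i: b_i>0\}$.

Rationality also holds for groups defined only over $\mathcal O$.

**Theorem B.** *For all $n,\delta$ there is $p_0$ with the following property. Suppose that $p\ge p_0$, and that $G$ is a $\ast$-rigid subgroup cut out in $\mathrm{GL}_n(\mathcal O)$ by polynomials over $\mathcal O$ of degree at most $\delta$. Then $\zeta_G^\ast$ is virtually rational in $q^{-s}$.*

**Theorem C (Onn's conjecture for large $p$).** *For every $n$ there is $p_0$ such that, for $p\ge p_0$ and all $\ell_1,\dots,\ell_n\geq 1$, the complex group algebra of $\operatorname{Aut}_{\mathcal O}(\bigoplus_i\mathcal O/\pi^{\ell_i})$ depends only on $q$ and the $\ell_i$. Likewise, for $p\ge p_0(\mathbf G)$ and all $\ell$, the algebra $\mathbb C[\mathbf G(\mathcal O/\pi^\ell)]$ depends only on $q$ and $\ell$.*

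Our bounds $p_0$ are not explicit, and we make no claim about small $p$ in positive characteristic. Some restriction is needed in Theorem A, since dependence on $q$ alone fails for $\mathrm{SL}_2$ at $p=2$ [HS].

The last theorem holds for every prime.

**Theorem D.** *Let $G$ be any compact $p$-adic analytic group, let $N$ be an open normal uniform subgroup, and put $N_\ell=N^{p^\ell}$. Then*
$$\sum_{\ell\ge0}\zeta^*_{G/N_\ell}(s)\,t^\ell=\sum_u u^{-s}W_u(p^{-s},t),$$
*where $u$ runs over the divisors of $|G:N|$ prime to $p$. Each $W_u(X,t)$ is rational over $\mathbb Q$, with denominator a product of factors $1-p^aX^bt^c$, $(b,c)\neq(0,0)$.*

Theorem D contains the main theorems of [SZ1] and [SZ2], by the following lemma.

**Lemma 1.1.** *Let $(G_\ell)$ be a descending basis of open normal subgroups of a $\ast$-rigid group $G$. Suppose that*
$$\sum_\ell\zeta^*_{G/G_\ell}(s)t^\ell=\frac{A(s,t)}{\prod_i(1-q^{a_i-b_is}t^{c_i})},$$
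*where $A$ is a Dirichlet polynomial over $\mathbb Q[t]$. Then $\zeta^\ast_G(s)\prod_{b_i>0}(1-q^{a_i-b_is})$ is a Dirichlet polynomial involving only those $m^{-s}$ that occur in $A$.*

*Proof.* If $\chi$ and a twist $\alpha\chi$ both factor through $G/G_\ell$, then so does $\alpha$. Hence each coefficient of $\zeta^*_{G/G_\ell}$ increases to the corresponding coefficient of $\zeta^*_G$. By rigidity, $Y=(1-t)\sum_\ell\zeta^*_{G/G_\ell}t^\ell$ is a Dirichlet series over $\mathbb Z[t]$, and $Y|_{t=1}=\zeta_G^*$. We have
$$Y\prod_{b_i>0}(1-q^{a_i-b_is}t^{c_i})=\frac{(1-t)A}{\prod_{b_i=0}(1-q^{a_i}t^{c_i})}.$$
The left side has coefficients in $\mathbb Q[t]$. The right side involves only the $m^{-s}$ occurring in $A$. Put $t=1$. ∎

### Method

As in [HMR, SZ1, SZ2], we describe irreducible characters by inducing linear ones. In positive characteristic there are two obstacles. Open subgroups do not form a definable family, and linear characters are not determined by boundedly many values.

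For the first, we use a group version of Vergne's polarisations [Ve], and show that these do lie in a definable family (§5). For the second, we never define the values of a linear character. We record only which definable subgroups it kills (§4). The structural facts needed are then first order, so we can prove them over $\mathbb Q_p$ and transfer them. The passage from pro-$p$ groups to the whole group (§6) iterates Clifford theory along normal $p$-subgroups, an idea also used in [Av, Ha].

## 2. Definable sets and counting

Let $F$ be the fraction field of $\mathcal O$ and $k$ its residue field. We use the Denef–Pas language. It has the ring language on $F$ and $k$, the Presburger language on $\mathbb Z$, the valuation $\operatorname{ord}$, and the angular component $\operatorname{ac}$. By convention both maps send $0$ to $0$.

A *definable set* is given by a formula without parameters, independent of $F$. We also allow quotients by definable equivalence relations. A *definable family* $(X_x)$ consists of the fibres of a definable relation. Its members themselves form a definable set, obtained by identifying parameters that give the same member. We often omit $x$.

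In §§2–6, statements about definable families are asserted for all $x$ and for *almost all $F$*. This means all $F$ whose residue characteristic exceeds a bound depending only on the formulas involved.

**Quantifier elimination** [Pa]. Let $y,\xi,z$ be tuples of variables in $F,k,\mathbb Z$ respectively. For almost all $F$, a formula in $(y,\xi,z)$ is equivalent to a finite disjunction of formulas
$$\psi(\xi,\operatorname{ac}\mathbf f(y))\wedge\theta(z,\operatorname{ord}\mathbf f(y)).$$
Here $\psi$ is a ring formula, $\theta$ is a Presburger formula, and $\mathbf f$ is a tuple of integer polynomials. We use four standard consequences.

**(T)** *A sentence true in $\mathbb Q_p$ for almost all $p$ is true in almost all $F$.*

Indeed, it is equivalent to a sentence about $k$. Every pseudofinite field of characteristic zero is elementarily equivalent to an ultraproduct of prime fields [Ax]. So a ring sentence true in almost all $\mathbb F_p$ is true in all finite fields of large characteristic.

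**(Q1)** *A non-empty member of a definable family of subsets of $F^m$ contains a non-empty open subset of its closure. In particular, definable subgroups of $\mathrm{GL}_n(\mathcal O)$ are closed.*

Indeed, stratifying by the vanishing of the components of $\mathbf f$ shows that the set is a finite union of locally closed sets.

**(Q2)** *A definable family of subsets of $k^m$, indexed by $x=(y,\xi,z)$, has the form $W_{\eta(x)}$. Here $(W_\eta)$ is a family definable in the ring $k$, and $\eta(x)$ is a definable tuple from $k$.*

Take $\eta$ to record $\xi$, $\operatorname{ac}\mathbf f(y)$ and the truth values of the formulas $\theta$.

**(Q3)** *For a definable family of sets $E\subseteq F$ there is $c$ such that each $E$ admits a set of at most $c$ points with this property: every ball missing those points is contained in $E$ or disjoint from $E$.*

For each root of the non-zero one-variable polynomials involved, take a nearest point of $F$. On a ball missing these points, $\operatorname{ord}\mathbf f$ and $\operatorname{ac}\mathbf f$ are constant.

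A *Presburger function* is a function $1_\Omega(z)\beta(z)q^{\alpha(z)}$, where $\Omega$ is a Presburger set, $\beta$ is a rational polynomial, and $\alpha$ is affine and integer-valued on $\Omega$. Call a function of $(y,\xi,z)$ *tame* if it is a fixed finite sum of terms
$$c_k(\xi,\operatorname{ac}\mathbf f(y))\,P(z,\operatorname{ord}\mathbf f(y)),$$
where $P$ is a Presburger function and $c_k$ is a rational-valued function depending only on the field $k$. The integration theorem for motivic constructible functions [Pa, CL, CGH], together with quantifier elimination, gives the following.

**(I)** *Let $X_x\subseteq\mathcal O^m$ be a definable family, and let $r$ be a definable integer-valued function with $q^r$ integrable on each $X_x$. Then $x\mapsto\int_{X_x}q^r$ is tame.*

A Presburger subset of $\mathbb N^r$ is a finite disjoint union of translates of free commutative monoids. This gives:

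**(R)** *If $a$ is tame, then $\sum_{z\in\mathbb N^r}a(y,\xi,z)\mathbf t^z$ is rational, with denominator a product of factors $1-q^{e}\mathbf t^{\mathbf c}$, $\mathbf c\ne0$. If there are no variables $y$, the series depends only on $(k,\xi)$. In that case the pairs $(e,\mathbf c)$ and a bound on the degree of the numerator can be chosen independently of $F$ and $\xi$.*

We need a weighted version, with parameters, of the counting theorems of Cluckers [HMR, Appendix] and Nguyen [Ng]. The proof follows their method of largest balls.

**Proposition 2.1.** *Let $Y_x$ be a definable family of finite sets, indexed by $x=(y,\xi,z)$, and let $b$ be a definable integer-valued function on it. Then $x\mapsto\sum_{E\in Y_x}q^{-b(E)}$ is tame.*

*Proof.* Every definable set is a quotient of a definable subset of some $\mathcal O^m$. So we may regard the elements of $Y_x$ as disjoint non-empty sets $E\subseteq\mathcal O^m$.

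We first make these sets compact and open. Write $\operatorname{cl}$ for closure. By (Q1) there is a least $j\ge0$ for which
$$E^\circ=\{u\in\operatorname{cl}E:(u+\pi^j\mathcal O^m)\cap\operatorname{cl}E\subseteq E\}$$
is non-empty. The finitely many sets $E^\circ\subseteq E$ are compact and disjoint. Take the least $j'\geq0$ for which the sets $E^\circ+\pi^{j'}\mathcal O^m$ are disjoint, and use these in place of the $E$.

For $u\in E$ and $1\le i\le m$, let $E_i(u)$ be the set of $i$-th coordinates of the points of $E$ that begin with $u_1,\dots,u_{i-1}$. Let $r_i(u)\geq0$ be least such that $E_i(u)$ contains a coset of $\pi^{r_i}\mathcal O$. Let $n_i(u)$ be the number of such cosets, and $E_i^\flat(u)$ their union. Put
$$E^\flat=\{u\in E:u_i\in E_i^\flat(u)\text{ for all }i\}.$$
Integrating successively in $u_m,\dots,u_1$ gives
$$\int_{E^\flat}\prod_i\frac{q^{r_i(u)}}{n_i(u)}\,du=1.\tag{1}$$

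We claim that $n_i(u)$ is determined by $k$ and a definable tuple from $k$. A coset of $\pi^{r_i-1}\mathcal O$ that meets $E_i^\flat(u)$ is not contained in $E_i(u)$. By (Q3), there are boundedly many such cosets. Choose representatives $v_\nu$ for them, and an element $\varpi$ of valuation $r_i-1$. Then $n_i(u)$ is the size of the disjoint union of the sets
$$\{\bar e\in k:e\in\mathcal O,\ v_\nu+\varpi e\in E_i^\flat(u)\}.$$
By (Q2), this disjoint union is a member $W_\eta$ of a fixed family definable in $k$. The set of all $\eta$ for which $W_\eta$ arises from some such choice is non-empty and definable from $(x,u)$. By (Q2) again, that set is $W'_{\eta'(x,u)}$ for a definable function $\eta'$. Thus $k$ and $\eta'(x,u)$ determine $n_i(u)$.

Multiply (1) by $q^{-b(E)}$, sum over $E$, and split the domain according to the values of these tuples $\eta'$. The result is a sum over $\eta'$ of integrals as in (I), each multiplied by a number depending only on $(k,\eta')$. It is therefore tame. ∎

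**The subanalytic case.** For a fixed prime $p$, Proposition 2.1 also holds for families indexed by $z$ and definable in the subanalytic language of $\mathbb Q_p$. Here (Q1) holds because the frontier of a subanalytic set has smaller dimension [DD], and (I) holds by [DD, Cl]. By cell decomposition [Cl], membership of $v$ in $E_i(u)$ depends only on the classes of boundedly many differences $v-v_\nu$ modulo a fixed group $1+p^e\mathbb Z_p$. So the numbers $n_i(u)$ are bounded, and hence definable. The proof then goes through without (Q2).

## 3. Definable subgroups

Fix $n$ and put $d=n^2$. Let $\Gamma=1+\pi M_n(\mathcal O)$, and let $I\le\mathrm{GL}_n(\mathcal O)$ be the group of matrices that are upper unitriangular modulo $\pi$.

Give $\pi^jE_{ab}$ the weight $nj+b-a$, where $E_{ab}$ is a matrix unit. List these matrices of positive weight as $\epsilon_0,\epsilon_1,\dots$, ordered first by weight and then by $a$. There are $n$ of each weight, so $\pi\epsilon_i=\epsilon_{i+d}$. Let $J^i$ be the $\mathcal O$-span of $\epsilon_i,\epsilon_{i+1},\dots$, and put $I^i=1+J^i$.

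Then $I=I^0>I^1>\cdots$ is a central series. The coefficient of $\epsilon_i$ gives an isomorphism $I^i/I^{i+1}\cong k$. All of this is definable uniformly in $i$.

For $H\le I$, write $H^i=H\cap I^i$. Call $i$ a *jump* of $H$ if $H^i\ne H^{i+1}$. A jump $i$ is *initial* if $i-d$ is not a jump.

**Lemma 3.1.** *Let $F=\mathbb Q_p$ with $p>n+1$, and let $H\le I$ be closed. If $i$ is a jump of $H$, so is $i+d$. For each initial jump $i$, choose $h_i\in H^i\setminus H^{i+1}$. Then $H$ is the product of the procyclic groups generated by the $h_i$, and there are at most $d$ of these.*

*Proof.* For $X\in J^i$, comparing weights gives $(1+X)^p\equiv1+pX\pmod{J^{i+d+1}}$. So $h_i^{p^e}$ generates $H^{i+ed}/H^{i+ed+1}$. The series is central, so the product decomposition follows by successive approximation. ∎

**Lemma 3.2.** *Let $H_0\le H\le\mathrm{GL}_n(\mathcal O)$ be definable families of groups, with $H_0$ open in $H$.*

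1. *If $H\le I$ and $i$ is a jump of $H$, then $H^i/H^{i+1}\to k$ is bijective.*
2. *If $H\le I$, then $|H:H_0|=q^e$ for a definable integer $e$.*
3. *If $H_0$ is normal in $H$, then the groups $[H,H]H_0$ form a definable family.*

*Proof.* Statement 1 is first order and clear over $\mathbb Q_p$, so (T) applies. In the same way, the set of jumps is stable under $i\mapsto i+d$ for almost all $F$. Thus $|H:H_0|=q^e$, where $e$ counts the jumps of $H$ that are not jumps of $H_0$. Moreover, $de$ is the sum of the initial jumps of $H_0$ minus the sum of those of $H$. This proves 2.

For 3, first let $F=\mathbb Q_p$. Every Sylow subgroup of $H$ has a number of generators bounded in terms of $n$. At $p$ this is Lemma 3.1. At other primes it holds because a finite nilpotent subgroup of $\mathrm{GL}_n(\overline{\mathbb Q}_p)$ is conjugate to a group of monomial matrices.

A finite group whose Sylow subgroups are $r$-generated is $(r+1)$-generated [Gu, Lu]. In an $r$-generated finite group, every element of the derived subgroup is a product of a number of commutators bounded in terms of $r$ [NS]. So there is $c=c(n)$ such that the products of $c$ commutators form a subgroup of $H/H_0$. This statement transfers by (T). ∎

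For $g\in\mathrm{GL}_n(\mathcal O)$, the groups $gI^ig^{-1}$ and their maps to $k$ depend only on the reduction $\bar g\in\mathrm{GL}_n(k)$. We call $\bar g$ a *frame*, and write $I_{\bar g}=gIg^{-1}$. Every pro-$p$ subgroup of $\mathrm{GL}_n(\mathcal O)$ lies in some $I_{\bar g}$. All results of §§3–5 apply to $I_{\bar g}$, with $\bar g$ as an extra parameter.

## 4. Coding linear characters

In this section, $Z\le H\le I$ are definable families of groups, with $Z$ open in $H$ and $[H,H]\le Z$.

**Proposition 4.1.** *Let $(B_y)$ be a definable family of subgroups of $H$. There is a definable family of finite sets $\mathcal X$, with the same parameters as $(H,Z)$, and a definable relation $R$, such that in each case there exists a bijection*
$$\operatorname{code}:\operatorname{Lin}(H/Z)\longrightarrow\mathcal X$$
*satisfying $\lambda|_{B_y}=1\iff R(y,\operatorname{code}(\lambda))$.*

We do not claim that the bijection is canonical or definable.

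*Proof.* Let $\mathcal S$ be the definable family of products of $Z$ with at most $d$ groups $B_y^i=B_y\cap I^i$. Over $\mathbb Q_p$, every subgroup of the abelian $p$-group $H/Z$ is $d$-generated, by Lemma 3.1. By the Burnside basis theorem, $\mathcal S$ is then closed under products. By (T), this holds for almost all $F$.

Fix $S\in\mathcal S$. Call $\kappa=(y,i)$ *critical for $S$* if $B_y^i\not\le S$ and $B_y^{i+1}\le S$. Let $S^+$ be the group generated by $S$ and all $B_y^i$ with $(y,i)$ critical. It is the least member of $\mathcal S$ containing these groups, so it is definable. Put $V=S^+/S$. By Lemma 3.2(1), each critical $\kappa$ gives a definable homomorphism
$$e_\kappa:k\cong B_y^i/B_y^{i+1}\longrightarrow V.$$

Over $\mathbb Q_p$, the group $V$ is elementary abelian of rank at most $d$. So the following first-order statements hold there.

* There are $r\le d$ and critical $\kappa_1,\dots,\kappa_r$ such that $e=\bigoplus_\nu e_{\kappa_\nu}:k^r\to V$ is bijective.
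* For every such $e$ and every critical $\kappa$, the map $e^{-1}e_\kappa$ is $k$-linear.

By (T), they hold for almost all $F$. Hence $V$ has a unique $k$-vector space structure making all the $e_\kappa$ linear. A linear functional is specified by $\kappa_1,\dots,\kappa_r$ and a vector in $k^r$, so the dual space $V^\vee$ is definable.

Fix a non-trivial additive character $\psi$ of $k$. Every character of $V$ is $\psi\circ f$ for a unique $f\in V^\vee$. It is trivial on $e_\kappa(k)$ exactly when $fe_\kappa=0$.

For $\lambda\in\operatorname{Lin}(H/Z)$, let $S(\lambda)$ be the largest member of $\mathcal S$ inside $\ker\lambda$. Then $\lambda|_{B_y}=1$ if and only if $B_y\le S(\lambda)$.

We claim that $S(\lambda)=S$ if and only if $\lambda|_S=1$ and $\lambda$ is non-trivial on $e_\kappa(k)$ for every $\kappa$ critical for $S$. Necessity is clear. Conversely, if $S<S(\lambda)$, then some $B_y^j\le\ker\lambda$ is not contained in $S$. Since $Z$ is open, there is a largest $i\geq j$ with $B_y^i\not\le S$. The pair $(y,i)$ is critical, and $\lambda$ kills $B_y^i$. This proves the claim.

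Each character of $S^+/S$ has $|H:S^+|$ extensions to $H/S$. We may therefore take
$$\mathcal X=\{(S,f,hS^+):S\in\mathcal S,\ f\in(S^+/S)^\vee,\ h\in H,\ fe_\kappa\ne0\text{ for all critical }\kappa\}.$$
For each $(S,f)$, match the extensions of $\psi\circ f$ with the cosets $hS^+$ in any way. The relation $R$ is $B_y\le S$. ∎

A *kernel formula* about $\lambda\in\operatorname{Lin}(H/Z)$ is a first-order formula that may also contain atomic statements "$\lambda|_{B_y}=1$". Here $(B_y)$ is any definable family of subgroups of $H$, and $y$ may be quantified. Apply Proposition 4.1 to the union of the families that occur. Any finite collection of kernel formulas then becomes a collection of ordinary formulas in $\operatorname{code}(\lambda)$. In particular:

**(K1)** The sets defined by a kernel formula, as $\lambda$ varies, lie in a definable family.

**(K2)** If a kernel formula holds for all parameters and all $\lambda$ over almost all $\mathbb Q_p$, then it does so over almost all $F$.

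Let $\lambda,\lambda'$ be linear characters of groups $H,H'$. Say that $w$ *intertwines $\lambda$ with $\lambda'$ on a group $A$* if
$$\lambda(h)=\lambda'(w^{-1}hw)\quad\text{for all }h\in A\cap H\cap wH'w^{-1}.$$
We omit $A$ when it is $\mathrm{GL}_n(\mathcal O)$.

For definable $A$ and $\lambda'=\lambda$, this is a kernel formula. It says that $\lambda$ kills the image of the homomorphism $h\mapsto h^{-1}w^{-1}hwZ$ into the abelian group $H/Z$. We treat a tuple $(\lambda_0,\dots,\lambda_r)$ of fixed length as one character of the block diagonal product $H_0\times\dots\times H_r$. In the same way, intertwining between any two of its entries is a kernel formula.

We use Mackey's criteria in the following form. The character $\operatorname{Ind}_H^P\lambda$ is irreducible if and only if no element of $P\setminus H$ intertwines $\lambda$ with itself. The characters $\operatorname{Ind}_H^P\lambda$ and $\operatorname{Ind}_{H'}^P\lambda'$ have a common constituent if and only if some element of $P$ intertwines $\lambda$ with $\lambda'$.

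## 5. Characters of definable pro-$p$ groups

Let $P\le I$ be closed. A pair $(H,\lambda)$, with $H$ open in $P$ and $\lambda\in\operatorname{Lin}(H)$, is *adapted to $P$* if $\operatorname{Ind}_{H^i}^{P^i}(\lambda|_{H^i})$ is irreducible for every $i$. For groups in definable families, Mackey's criterion shows that this is a kernel formula.

**Proposition 5.1.** *Let $P\le I$ be a definable family of groups. There is a definable family $\mathcal H$ of subgroups of $P$ such that every $\phi\in\operatorname{Irr}(P)$ is induced from an adapted pair. The adapted pairs $(H,\lambda)$ inducing $\phi$ form one $P$-conjugacy class, of size $\phi(1)$, and they all have $H\in\mathcal H$.*

*Proof.* Let $\mathcal H$ consist of those subgroups that are products of at most $d$ sets of the form
$$\{g\in P^i:\operatorname{tr}\big(a(g^{-1}Y_\nu g-Y_\nu)\big)\in\mathcal O\text{ for }1\le \nu\le d\},\tag{2}$$
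where $i\geq0$ and $a,Y_1,\dots,Y_d\in M_n(F)$. This family is definable, is stable under conjugation by $P$, and contains every $P^i$.

**Step 1. Lie theory over $\mathbb Q_p$.** Let $F=\mathbb Q_p$ with $p>d+2$. A closed subgroup $H\le I$ is torsion-free of dimension less than $p$, and hence saturable [GK]. Thus $\mathfrak h=\log H$ is a Lie $\mathbb Z_p$-lattice in $M_n(\mathbb Z_p)$, and $\log[H,H]=[\mathfrak h,\mathfrak h]$ [GS].

For an ideal $\mathfrak a$ of $\mathfrak h$, the action of $\mathfrak h$ on $\mathfrak a/p\mathfrak a$ is nilpotent. So $d$ successive brackets with $\mathfrak h$ send $\mathfrak a$ into $p\mathfrak a$. The coefficients in degree $j$ of the Hausdorff series, and the number $1/j!$, have $p$-adic valuation at least $-(j-1)/(p-1)$. It follows that, for $X,Y\in\mathfrak h$,
$$\log(e^Xe^Y)\in X+Y+[\mathfrak h,\mathfrak h],\qquad e^{-X}Ye^X-Y\in[X,\mathfrak h].\tag{3}$$
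In particular, if $\lambda\in\operatorname{Lin}(H)$, then $\lambda\circ\exp$ is an additive character of $\mathfrak h$ that kills $[\mathfrak h,\mathfrak h]$.

**Step 2. Over $\mathbb Q_p$, a pair $(H,\lambda)$ adapted to some $P^j$ has $H\in\mathcal H$.** It suffices to treat $j=0$. Put $\mathfrak p^i=\log P^i$ and $\mathfrak h^i=\log H^i$. Identify the $p$-power roots of unity with $\mathbb Q_p/\mathbb Z_p$. Extend $\lambda\circ\exp$ to a character
$$f(X)=\operatorname{tr}(aX)+\mathbb Z_p$$
of $M_n(\mathbb Z_p)$, and put $\omega(X,Y)=f([X,Y])$. The lattice $\mathfrak h$ is isotropic for $\omega$.

Let $R_i$ be the stabiliser of $f|_{\mathfrak p^i}$ in $P^i$. It has the form (2), with the $Y_\nu$ generating $\mathfrak p^i$. Its elements intertwine $\lambda|_{H^i}$ with itself, so $R_i\le H^i$ by Mackey's criterion. We show that, for all $i$,
$$\text{(a)}\quad(\mathfrak h^i)^\perp\cap\mathfrak p^i=\mathfrak h^i,\qquad\qquad\text{(b)}\quad H^i=R_iH^{i+1}.$$
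Statement (a) holds for large $i$, because $H$ is open. It suffices to deduce (a) and (b) for $i$ from (a) for $i+1$.

Suppose that no element of $\mathfrak p^i\setminus\mathfrak p^{i+1}$ is orthogonal to $\mathfrak h^{i+1}$. Then $\mathfrak h^i\subseteq(\mathfrak h^i)^\perp\cap\mathfrak p^i\subseteq\mathfrak h^{i+1}$, and both statements follow.

Otherwise, let $X$ be such an element. By (a) for $i+1$ and duality for finite abelian groups, $\omega$ maps $\mathfrak h^{i+1}$ onto the dual of $\mathfrak p^{i+1}/\mathfrak h^{i+1}$. After subtracting an element of $\mathfrak h^{i+1}$ from $X$, we may assume that $\omega(X,\mathfrak p^{i+1})=0$. Since $\mathfrak p^i=\mathbb Z_pX+\mathfrak p^{i+1}$, we get $\omega(X,\mathfrak p^i)=0$. By (3), $e^X\in R_i\setminus P^{i+1}$. This proves (b). It also gives $\mathfrak p^i=\mathfrak h^i+\mathfrak p^{i+1}$, and (a) follows from (a) for $i+1$.

By (b), the generators $h_i$ in Lemma 3.1 can be chosen in $R_i$. So $H$ is a product of at most $d$ of the groups $R_i$, and $H\in\mathcal H$.

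**Step 3. An induction valid over any $F$.** Fix $j$. We consider only characters that factor through the quotient by $P^j$, and only pairs with $P^j\le\ker\lambda$. Consider two statements.

* $U(i)$, for $i\le j$: every $\phi\in\operatorname{Irr}(P^i/P^j)$ is induced from a pair adapted to $P^i$ whose group lies in $\mathcal H$, and all adapted pairs inducing $\phi$ are $P^i$-conjugate.
* $D(i)$, for $i<j$: if $(H,\lambda)$ is adapted to $P^{i+1}$ and $H\in\mathcal H$, then one of the following holds.
  * ($\alpha$) The character $\operatorname{Ind}_H^{P^i}\lambda$ is irreducible.
  * ($\beta$) There is $E\in\mathcal H$ with $E\cap P^{i+1}=H$, $EP^{i+1}=P^i$ and $\lambda|_{[E,E]}=1$.

Clearly $U(j)$ holds. We show that $U(i+1)$ and $D(i)$ imply $U(i)$.

Let $\phi\in\operatorname{Irr}(P^i/P^j)$. Let $\theta$ be a constituent of $\phi|_{P^{i+1}}$, induced from an adapted pair $(H,\lambda)$ with $H\in\mathcal H$. Let $T$ be the stabiliser of $(H,\lambda)$ in $P^i$. Mackey's criterion gives $T\cap P^{i+1}=H$.

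In case ($\alpha$), we have $T=H$, and $(H,\lambda)$ is adapted to $P^i$ and induces $\phi$.

In case ($\beta$), the character $\lambda$ extends to $E$, and $T=E$. We have
$$\operatorname{Ind}_{P^{i+1}}^{P^i}\theta=\sum_{\lambda^+}\operatorname{Ind}_E^{P^i}\lambda^+,$$
where $\lambda^+$ runs over the extensions of $\lambda$. Each summand restricts to $\theta$. So the summands are irreducible, and they are distinct by Frobenius reciprocity. Exactly one pair $(E,\lambda^+)$ therefore induces $\phi$, and it is adapted.

For uniqueness, let $(H_1,\lambda_1)$ be any adapted pair inducing $\phi$. Its restriction to $P^{i+1}$ induces a constituent of $\phi|_{P^{i+1}}$. By Clifford's theorem and $U(i+1)$, after conjugation we may assume that this restriction is $(H,\lambda)$. Then $H_1\le T$, and comparing degrees gives $H_1=T$. So $(H_1,\lambda_1)$ is the pair just found. This proves $U(i)$.

**Step 4. Transfer.** Over $\mathbb Q_p$, the statement $U(i+1)$ implies $D(i)$. Indeed, $|P^i:P^{i+1}|\le p$, so if ($\alpha$) fails then $\operatorname{Ind}_H^{P^{i+1}}\lambda$ is $P^i$-invariant. The conjugacy assertion in $U(i+1)$ then gives $TP^{i+1}=P^i$, where $T$ is again the stabiliser of $(H,\lambda)$. As $T/H$ is cyclic, $\lambda$ extends to $T$. This gives a pair adapted to $P^i$, so $T\in\mathcal H$ by Step 2. Thus ($\beta$) holds with $E=T$.

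By induction, $D(i)$ holds for all $i<j$ over almost all $\mathbb Q_p$. It is expressed by a single kernel formula, with $i,j,H$ among the parameters. Here we take $Z=[H,H]P^j$ and use Lemma 3.2(3) for $Z$ and for $[E,E]P^j$. By (K2), $D(i)$ holds for all $i<j$ over almost all $F$, with a bound on $p$ independent of $i$ and $j$.

Step 3 now gives $U(0)$ for every $j$. Finally, the stabiliser in $P$ of an adapted pair $(H,\lambda)$ is $H$. Its conjugacy class therefore has size $|P:H|=\phi(1)$. ∎

## 6. The general theorem

Let $\Delta\le D\le G\le\mathrm{GL}_n(\mathcal O)$ be definable families of groups, indexed by $x=(y,\xi,z)$ with $z\in\mathbb N^r$. Assume that $\Delta$ is open and normal in $G$, and that
$$\Delta\le N:=G\cap\Gamma,\qquad [G,G]\le D.$$
Write $\Lambda=\operatorname{Lin}(G/D)=\Lambda_p\times\Lambda_{p'}$ for the decomposition into $p$-part and prime-to-$p$ part. Put
$$\zeta_x(s)=\sum_{\chi\in\operatorname{Irr}(G/\Delta)/\Lambda}\chi(1)^{-s},$$
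and set $\zeta_x=0$ if $x$ lies outside the parameter set.

**Theorem 6.1.** *For almost all $F$ and all $(y,\xi)$, the series $\sum_z\zeta_x(s)\mathbf t^z$ is a finite $\mathbb Q$-linear combination of terms $m^{-s}\mathbf t^{z'}$, divided by a product of factors $1-q^{a-bs}\mathbf t^{\mathbf c}$ with $(b,\mathbf c)\ne0$.*

*If there are no variables $y$, the series depends only on $(k,\xi)$. In that case the triples $(a,b,\mathbf c)$, and a constant $C$ with $m\le q^C$ and $|z'|\le C$, can be chosen independently of $F$ and $\xi$.*

A bar denotes the image in $\mathrm{GL}_n(k)$, and $O_p$ denotes the largest normal pro-$p$ subgroup.

### 6.1. Subgroups of $\mathrm{GL}_n(k)$

**Lemma 6.2.** *If $p$ is large in terms of $n$, then every $S\le\mathrm{GL}_n(k)$ satisfies $H^i(S/O_p(S),\mathbb Z/p)=0$ for $i=1,2$.*

*Proof.* By Larsen and Pink [LP, Theorem 0.2], $S$ has normal subgroups $S_1\ge S_2\ge S_3$ with the following properties:

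* $|S:S_1|$ is bounded in terms of $n$;
* $S_1/S_2$ is a direct product of simple groups of Lie type in characteristic $p$;
* $S_2/S_3$ is abelian of order prime to $p$;
* $S_3$ is a $p$-group.

For large $p$ it follows that $S_3=O_p(S)$, and that $H^i(S/S_3,\mathbb Z/p)$ embeds in $H^i(S_1/S_3,\mathbb Z/p)=H^i(S_1/S_2,\mathbb Z/p)$. For $p\ge5$, the group $S_1/S_2$ is perfect, with Schur multiplier of order prime to $p$ [St]. So these groups vanish for $i=1,2$. ∎

We also note that $u\in S$ lies in $O_p(S)$ if and only if
$$(u_1-1)\cdots(u_n-1)=0\quad\text{for all }S\text{-conjugates }u_1,\dots,u_n\text{ of }u.\tag{4}$$
Indeed, $O_p(S)$ is conjugate to a unitriangular group. Conversely, (4) places the normal closure of $u$ in $1+A$ for a nilpotent algebra $A$. Thus, for $N\le K\le G$, the group $O_p(K)$ is first-order definable from $K$.

### 6.2. Towers

Put $K_{-1}=G$. A *tower of length $e$* is a sequence $\tau=(M_j,\phi_j)_{0\le j\le e}$, with $\phi_j\in\operatorname{Irr}(M_j/\Delta)$, such that
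$$M_0=N,\qquad K_j=\operatorname{Stab}_{K_{j-1}}(\phi_j),\qquad M_{j+1}=O_p(K_j),$$
and $\phi_{j+1}$ lies over $\phi_j$. We have $M_j\le M_e\le K_e\le K_j$. So $\phi_e|_{M_j}$ is a multiple of $\phi_j$, and a tower is determined by its last pair.

Given a frame $\bar g$ with $M_e\le I_{\bar g}$, a *presentation* of $\tau$ is a tuple $(M_j,H_j,\lambda_j)_{j\le e}$ in which $(H_j,\lambda_j)$ is adapted to $M_j$ and induces $\phi_j$. We regard $(\lambda_j)$ as one character of $\prod_jH_j/[H_j,H_j]\Delta$.

**Lemma 6.3.** *For fixed $e$, the groups $M_j,H_j,K_j$ occurring in presentations lie in definable families. Being a presentation is a kernel formula, and kernel formulas define the $K_j$.*

*Proof.* Suppose inductively that $M_0,\dots,M_e$ lie in a definable family. By Proposition 5.1, so do the $H_j$. By Mackey's criteria:

* $g\in K_{j-1}$ lies in $K_j$ if and only if some element of $M_jg$ intertwines $\lambda_j$ with itself;
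* $\phi_{j+1}$ lies over $\phi_j$ if and only if some element of $M_{j+1}$ intertwines $\lambda_j$ with $\lambda_{j+1}$.

Together with adaptedness and (4), these give the required kernel formulas. By (K1), the groups $K_e$ and $M_{e+1}=O_p(K_e)$ lie in definable families, which continues the induction. ∎

From now on, towers have length $d$, and we write
$$(M,\phi,K,H,\lambda)=(M_d,\phi_d,K_d,H_d,\lambda_d).$$
By Lemma 3.2, each $|M_{j+1}:M_j|$ is a power of $q$. Since $|M_{d+1}:N|<q^d$, some two consecutive groups are equal. From that point the tower is constant. Hence
$$M=O_p(K).\tag{5}$$

### 6.3. A formula for $\zeta_x$

The group $G$ acts on the set $\mathcal T$ of towers by conjugation, and the stabiliser of $\tau$ is $K$. The group $\Lambda_p$ acts by twisting all the $\phi_j$. The two actions commute. Let $L$ be the stabiliser in $G$ of the orbit $\Lambda_p\tau$.

The *type* of $\tau$ is the quadruple $\sigma=(\bar G,\bar D,\bar K,\bar L)$. It depends only on $\Lambda_p\tau$. Define
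$$w_\sigma(s)=|\bar G:\bar L|^{-1}\,|\bar G:\bar K|^{-s}\sum_\rho\rho(1)^{-s},$$
where $\rho$ runs over the orbits of $\Lambda_{p'}=\operatorname{Lin}(\bar G/\bar D)_{p'}$ on $\operatorname{Irr}(\bar K/O_p(\bar K))$. This Dirichlet polynomial depends only on $\sigma$. It involves only terms $m^{-s}$ with $m\le q^d$.

**Lemma 6.4.** *We have*
$$\zeta_x(s)=\sum_{\tau\in\mathcal T/\Lambda_p}w_{\sigma(\tau)}(s)\,\phi(1)^{-s}.$$

*Proof.* Apply the Clifford correspondence successively to $M_j\trianglelefteq K_{j-1}$. It shows that $(\tau,\psi)\mapsto\operatorname{Ind}_K^G\psi$ is a bijection from $G$-orbits of pairs, with $\psi\in\operatorname{Irr}(K\mid\phi)$, onto $\operatorname{Irr}(G/\Delta)$.

Since $M/\Delta$ is a $p$-group, the obstruction in $H^2(K/M,\mathbb C^\times)$ to extending $\phi$ has $p$-power order. Indeed, it vanishes on Sylow subgroups at the other primes, by the coprime extension theorem [Is, Chapters 8 and 11]. By (5) and Lemma 6.2, $H^2(K/M,\mathbb C^\times)$ has no $p$-torsion. So $\phi$ extends to $K$.

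The same lemma shows that $\operatorname{Lin}(K/M)$ has order prime to $p$, while $\phi(1)$ is a power of $p$. Hence there is a unique extension $\hat\phi$ whose determinant has $p$-power order. By Gallagher's theorem,
$$(\tau,\rho)\longmapsto\chi_{\tau,\rho}=\operatorname{Ind}_K^G(\hat\phi\rho),\qquad\rho\in\operatorname{Irr}(K/M),$$
is a bijection from $G$-orbits of pairs onto $\operatorname{Irr}(G/\Delta)$. Uniqueness of $\hat\phi$ gives
$$\alpha\beta\chi_{\tau,\rho}=\chi_{\alpha\tau,\beta\rho}\qquad(\alpha\in\Lambda_p,\ \beta\in\Lambda_{p'}).$$

Next, $L$ fixes every $\rho$. The relation ${}^g\tau=\alpha\tau$ defines a homomorphism $L\to\Lambda_p/\operatorname{Stab}_{\Lambda_p}(\tau)$ with kernel $K$. So $L/K$ is a $p$-group. By Lemma 6.2, $L/O_p(L)$ has no non-trivial $p$-quotient, and hence $L=K\,O_p(L)$. Moreover,
$$[O_p(L),K]\le O_p(L)\cap K\le M.$$
So $L$ acts on $K/M$ by inner automorphisms.

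An element of $\operatorname{Irr}(G/\Delta)/\Lambda$ therefore corresponds to a $(G\times\Lambda_p)$-orbit of towers, together with a $\Lambda_{p'}$-orbit on $\operatorname{Irr}(K/M)$. Each such orbit of towers consists of $|G:L|$ orbits of $\Lambda_p$. Since $\chi_{\tau,\rho}(1)=|G:K|\phi(1)\rho(1)$, the formula follows. ∎

### 6.4. Proof of Theorem 6.1

For every pro-$p$ subgroup $A\le G$, restriction maps $\Lambda_p$ onto $\operatorname{Lin}(A/A\cap D)$. A tower is determined by its last pair, so Mackey's criterion gives
$$L=\{g\in N_G(M):\text{some element of }Mg\text{ intertwines }\lambda\text{ with itself on }D\}.$$
Thus the type is given by kernel formulas. By (K1) and (Q2), all types lie in a family $(\sigma_\eta)$ definable in the ring $k$.

We now count the presentations, in a fixed frame, of the towers in one orbit $\Lambda_p\tau$. By Proposition 5.1, the adapted pairs inducing members of $\Lambda_p\phi$ form a single $(M\times\Lambda_p)$-orbit. This orbit has size $|M:T|\,|H:H\cap D|$, where
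$$T=\{w\in N_M(H):w\text{ intertwines }\lambda\text{ with itself on }D\}.$$
The last adapted pair determines the tower. For each $j<d$ there are then $|M_j:H_j|$ choices of $(H_j,\lambda_j)$. So the number of presentations is
$$q^b=|M:T|\,|H:H\cap D|\prod_{j<d}|M_j:H_j|.\tag{6}$$

Apply Proposition 4.1 to all the kernel formulas used above, including the one for $T$. By Lemma 3.2(2), the integer $b$ is a definable function of the groups and the code.

Let $Y_{x,\eta,\bar g,a}$ be the set of tuples
$$\big((M_j)_j,\ (H_j)_j,\ \operatorname{code}(\lambda_0,\dots,\lambda_d)\big)$$
that come from presentations, in the frame $\bar g$, of towers of type $\sigma_\eta$ with $\phi(1)=q^a$. This is a definable family. Its members are finite, because all the groups contain $\Delta$. By Proposition 2.1, the function
$$\nu(x,\eta,\bar g,a)=\sum_{Y_{x,\eta,\bar g,a}}q^{-b}$$
is tame.

For each quadruple of groups $\sigma$ in the family $(\sigma_\eta)$ for which $w_\sigma$ is defined, choose an index $\eta_\sigma$. Choose also a frame $\bar g_\sigma$ in which $O_p(\bar K)$ is unitriangular. These choices involve only $k$. Every tower of type $\sigma$ has presentations in this frame. By (6), the number $\nu(x,\eta_\sigma,\bar g_\sigma,a)$ counts the $\Lambda_p$-orbits of towers of type $\sigma$ with $\phi(1)=q^a$. Lemma 6.4 gives
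$$\sum_z\zeta_x(s)\mathbf t^z=\sum_\sigma w_\sigma(s)\sum_{z,a}\nu(x,\eta_\sigma,\bar g_\sigma,a)\,q^{-as}\mathbf t^z.$$

Apply (R) to the inner sums, treating $(\xi,\eta,\bar g)$ as residue field parameters. This proves the first assertion. If there are no variables $y$, the inner sums have a common denominator and a common degree bound, independent of $F$, $\xi$ and $\sigma$. Every term then depends only on $(k,\xi)$. This proves the second assertion. ∎

## 7. Proofs of Theorems A, B and C

**Theorem A.** The generic fibre of $\mathbf G$ is a smooth closed subgroup of some $\mathrm{GL}_n$. The same is therefore true of $\mathbf G$ after inverting finitely many primes. For $\ell\geq1$ put
$$G=\mathbf G(\mathcal O),\qquad\Delta=G\cap(1+\pi^\ell M_n(\mathcal O)).$$
By smoothness, $G/\Delta=\mathbf G(\mathcal O/\pi^\ell)$. Take $D=G$ for $\zeta$, and $D=[G,G]\Delta$ for $\widetilde\zeta$. The latter family is definable by Lemma 3.2(3).

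Theorem 6.1 with $x=\ell$ gives part 1. The coefficients of $\zeta_G^*$ are the increasing limits of those of the finite quotients, so they depend only on $q$. Lemma 1.1 now gives part 2. ∎

**Theorem B.** By linear algebra, a number of equations bounded in terms of $n$ and $\delta$ suffices. Take their coefficients as the parameter $y$. The condition that the zero set is a subgroup is first order. Define $\Delta$ and $D$ as above, and apply Theorem 6.1 and Lemma 1.1. ∎

**Theorem C.** The zeta function of a finite group determines its complex group algebra. So the second assertion follows from Theorem A.

For the first, let $G$ be the stabiliser in $\mathrm{GL}_n(\mathcal O)$ of the lattice $\mathcal L=\bigoplus_i\pi^{\ell_i}\mathcal O$. Let $\Delta$ be the kernel of its action on $\mathcal O^n/\mathcal L$. Since $\mathcal L\subseteq\pi\mathcal O^n$, we have $\Delta\le\Gamma$. By Nakayama's lemma, every automorphism of $\mathcal O^n/\mathcal L$ lifts to $G$. Apply Theorem 6.1 with $D=G$ and $x=(\ell_1,\dots,\ell_n)$. ∎

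## 8. Proof of Theorem D

Now $p$ is any prime, and $G,N$ are as in Theorem D. Put $m=|G:N|$ and $e=\dim N$. We make the whole set $\operatorname{Irr}(G)$ definable by means of a bounded form of Brauer induction. "Bounded" means bounded in terms of $p,m,e$. The *norm* of a virtual character is its inner product with itself.

**Lemma 8.1.** *There is $C$ such that, for all $\ell$, every $\chi\in\operatorname{Irr}(G/N_\ell)$ has an expression*
$$\chi=\sum_{i=1}^{c}\pm\operatorname{Ind}_{H_i}^G\lambda_i,\qquad c\le C,\tag{7}$$
*in which $N_\ell\le H_i$, $\lambda_i\in\operatorname{Lin}(H_i/N_\ell)$, each induced character has norm at most $C$, and $|G:H_i|\le C|G:H_j|$ for all $i,j$.*

*Proof.* Work modulo $N_\ell$. Consider pairs $(H,\psi)$ such that $\psi\in\operatorname{Irr}(H)$ induces $\chi$, and $\psi|_{H\cap N}$ is a multiple of a character $\eta$ that induces irreducibly to $N$. The Clifford correspondence provides such a pair. Choose one with $H$ minimal, and put $Q=H\cap N$ and $\bar Q=Q/\ker\eta$.

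Let $A/\ker\eta$ be a characteristic abelian subgroup of $\bar Q$. Then $A$ is normal in $H$. Choose a linear constituent of $\eta|_A$. The Clifford correspondents of $\psi$ and $\eta$ over this constituent give another pair of the same kind. By minimality, the constituent is $H$-invariant. So every characteristic abelian subgroup of $\bar Q$ is central.

We now use a standard argument of P. Hall. If $\bar Q$ had class at least $3$, the penultimate non-trivial term of its lower central series would be abelian and non-central. So its class is at most $2$. If $\bar Q/Z(\bar Q)$ had exponent $p^j$ with $j\ge2$, the $p^{j-1}$-th powers would generate a non-central characteristic abelian subgroup. So $\bar Q/Z(\bar Q)$ is elementary abelian.

Let $Z$ be the preimage of $Z(\bar Q)$ in $Q$, and write $\eta|_Z=\eta(1)\mu$. Since $N$ has rank $e$, we have $|Q:Z|\le p^e$, and so $|H:Z|\le mp^e$. Since the class is at most $2$, we have $\eta(1)^2=|Q:Z|$ and $\operatorname{Ind}_Z^Q\mu=\eta(1)\eta$. It follows that $\operatorname{Ind}_Z^G\mu$ has norm at most $mp^e$.

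Apply Brauer's induction theorem to the trivial character of the bounded group $H/Z$, and multiply by $\psi$. As $\psi(1)^2\le|H:Z|$, this writes $\psi$ as a signed sum of boundedly many characters $\operatorname{Ind}_E^H\vartheta$, with $E/Z$ nilpotent and $\vartheta\in\operatorname{Irr}(E\mid\mu)$.

The group $Z/\ker\mu$ is central in $E/\ker\mu$, so the latter is nilpotent. Hence each $\vartheta$ is induced from a linear character $\lambda_i$ that extends $\mu$, on a group $H_i$ with $Z\le H_i\le H$. Then $\operatorname{Ind}_{H_i}^G\lambda_i$ is a summand of $\operatorname{Ind}_Z^G\mu$, so it has bounded norm. The ratios of the indices are at most $|H:Z|$. ∎

We now work in the subanalytic language of $\mathbb Q_p$. We use the following results of du Sautoy [dS]; see also [SZ1, §§2 and 6]. The group $G$, the $p$-adic power map on $N$ and the filtration $(N_\ell)$ are definable. Each open subgroup $H$ has a basis, consisting of a transversal $(g_j)$ of $H\cap N$ in $H$ and elements $h_1,\dots,h_e\in H\cap N$. Every element of $H$ is uniquely of the form
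$$g_jh_1^{v_1}\cdots h_e^{v_e},\qquad v_i\in\mathbb Z_p.$$
The set of bases is definable, and so is the function $\log_p|N:H\cap N|$.

A linear character of $H$ takes values in a fixed group of roots of unity isomorphic to $\mathbb Q_p/\mathbb Z_p\times\mathbb Z/m'$, where $m'$ is the prime-to-$p$ part of $m$. It is determined by its values on a basis. The condition that given values define a homomorphism is first order. So the pairs $(H,\lambda)$ form a definable set, and evaluation of $\lambda$ is definable.

By Mackey's formula, $\langle\operatorname{Ind}_H^G\lambda,\operatorname{Ind}_{H'}^G\lambda'\rangle$ is the number of intertwining double cosets. For fixed $j$, the statement that this number is at least $j$ is first order. The lists as in (7) that satisfy the bounds of Lemma 8.1 therefore form a definable family indexed by $\ell$.

By the Cauchy–Schwarz inequality, inner products between the induced characters in such lists are at most $C$. So the inner product of the virtual characters given by two lists is a bounded definable function. The degree $\sum\pm|G:H_i|$ is $|N:H_1\cap N|$ times a rational number from a finite set, and this number is determined definably.

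A list gives an irreducible character exactly when its virtual character has norm $1$ and positive degree. Two such lists give the same character exactly when their inner product is $1$. Twisting by $\alpha\in\operatorname{Lin}(G/N_\ell)$ replaces each $\lambda_i$ by $\alpha|_{H_i}\lambda_i$, so twist equivalence is definable too.

Every irreducible character of $G$ has degree $up^a$ with $u\mid m'$. For each $u$, we have shown that the irreducible characters of $G/N_\ell$ of degree $up^a$ form a definable family of finite sets indexed by $(a,\ell)$. So do their twist classes. The subanalytic case of Proposition 2.1, together with (R), proves Theorem D. ∎
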